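\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cs}{\mathfrak{cs}}
\newcommand{\act}{\mathfrak a}
\newcommand{\F}{\mathfrak F}
\newcommand{\bL}{\mathbf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\ve}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conds}[thm]{Condition}
\newtheorem{situ}[thm]{Situation}
\numberwithin{equation}{section}

\begin{document}
\title[Floer homology and Lagrange multipliers]
{$SO(3)$-Floer homology of 3-manifolds with boundary via Lagrange multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fukaya's gluing theorem expresses $SO(3)$ instanton homology as the Floer
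homology of two immersed Lagrangian submanifolds with bounding cochains. We give
a shorter route to it. An instanton on the cylinder over the closed 3-manifold
and a Floer strip are coupled only through an ordinary differential equation for
finitely many Lagrange multipliers. This gives a complete proof when the
Lagrangian submanifolds are embedded, with no degenerate metric, matching
condition or adiabatic limit. Heegaard splittings reduce the general case to the
embedded one. The reduction takes as given immersed Lagrangian Floer theory over
$\Z_2$, which the statement presupposes, and its K\"unneth theorem, which we
know in print only in characteristic zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a compact connected oriented 3-manifold $M$ with nonempty boundary $\Sigma$,
and an $SO(3)$ bundle $\mathcal E$ on $M$ whose class $w_2$ is nonzero on every
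component of $\Sigma$. Write $R(M)$ and $R(\Sigma)$ for the spaces of flat
connections modulo determinant one gauge transformations. We keep the standing
hypothesis of \cite[Situation 2.1]{Fu1}: $R(M)$ is cut out transversally, and
the Lagrangian immersion $R(M)\to R(\Sigma)$ has transversal self-intersections.
Let $\Lambda_0$ be the universal Novikov ring over $\Z_2$, with variable $T$ and
maximal ideal $\Lambda_+$. The sign $\equiv$ means congruence modulo $\Lambda_+$.

The following is the main theorem of Fukaya's paper \cite{Fu1}. It concerns the
immersed Floer theory of Akaho and Joyce \cite{AJ} with $\Z_2$ coefficients. The
formal properties of that theory which we use are listed in Condition
\ref{floer}.

\begin{thm}\label{main}
Assume Condition \ref{floer}.
\begin{enumerate}
\item The filtered $A_\infty$ algebra $CF(R(M))$ has a bounding cochain $b_M$
whose gauge equivalence class depends only on $(M,\mathcal E)$.
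\item Let $Y=M_1\cup_\Sigma -M_2$ be glued, with its bundle, from two such
pieces, and let $R(M_1)$ be transversal to $R(M_2)$, as in
\cite[Section 5]{Fu1}. Then there is an isomorphism of $\Lambda_0$ modules
\[
HF(Y;\Lambda_0)\cong HF((R(M_1),b_{M_1}),(R(M_2),b_{M_2})).
\]
It is induced by an isomorphism of complexes which is $\equiv\mathrm{id}$.
\item If $R(M)$ is embedded, then $b_M=0$.
\end{enumerate}
\end{thm}

On $Y$ we use the $SO(3)$ gauge transformations which lift to determinant one
transformations on each of the two pieces. This is the group for which the flat
connections on $Y$ form the fiber product of $R(M_1)$ and $R(M_2)$.

All the gauge theory is contained in the next result, which does not depend on
Condition \ref{floer}. It includes \cite[Corollary 1.2]{Fu1}.

\begin{thm}\label{embedded}
Let a closed connected 3-manifold $Y$ be divided along $\Sigma$ into pieces
$Y_0,Y_1$ as above, except that the pieces may be disconnected. Suppose that
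$R(Y_0)$ and $R(Y_1)$ are embedded. Then Oh's Floer homology of this pair is
defined, and
\[
HF(Y;\Z_2)\cong HF(R(Y_0),R(Y_1);\Z_2)
\]
compatibly with the relative $\Z_4$ gradings. If the pair is transversal, there
is an isomorphism of complexes over $\Lambda_0$ which is $\equiv\mathrm{id}$ and
is canonical up to chain homotopy.
\end{thm}

Theorem \ref{main} falls short of an unconditional proof of Fukaya's statement
in two respects. First, we do not prove Condition \ref{floer}. Its first half is
the existence of the $\Z_2$ theory, which \cite{Fu1} also takes for granted in
order to state the theorem. Its second half is the K\"unneth theorem for the
product with a diagonal. Over $\R$ the K\"unneth theorem is in \cite{Am,Fu2},
but we know no written account over $\Z_2$. Second, the isomorphism in (2) is
called canonical in \cite{Fu1}. In the immersed case ours is built from Heegaard
splittings of $M_1$ and $M_2$. We show that the classes of the $b_{M_i}$ are
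independent of these splittings, but not that the isomorphism is.

The argument of \cite{Fu1} uses the anti-self-duality (ASD) equation for a
degenerate metric. It defers the Fredholm theory of that equation, and a virtual
technique for moduli spaces without Kuranishi structure, to later work.
Dostoglou and Salamon \cite{DS} had treated mapping tori by an adiabatic limit.
Daemi, Fukaya and Lipyanskiy \cite{DFL1} proved the embedded case, over $\Z$,
for connected pieces with two boundary components. Theirs is the closest earlier
result. It rests on the mixed equation, in which an instanton is matched with a
holomorphic curve along a hypersurface. The regularity, compactness and Fredholm
theory of that equation fill the companion paper \cite{DFL2}. The recent
preprint \cite{Wu} uses the same equation. We use none of these results. Our
only partial differential equations are the ASD equation on $\R\times Y$ and
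Floer's equation on a strip.

Here is the idea. A holonomy perturbation $v$ in a collar of $\Sigma$ is also a
Hamiltonian on $R(\Sigma)$. The perturbed Chern--Simons functional $\cs_v$ and
the perturbed symplectic action $\act_v$ have the same critical points and
values. We regard $v$ as a variable and consider
\[
\F(A,\gamma,v)=\cs_v(A)-\act_v(\gamma).
\]
Then $v$ is a Lagrange multiplier, which forces the connection $A$ and the path
$\gamma$ to agree at a critical point. Our chain map counts gradient lines of
$\F$ which start at a pair of generators and end anywhere on this diagonal. The
one new estimate is a bound for $v$. It comes from an elementary inequality for
Hamiltonian chords, Lemma \ref{key}.

Several ingredients are borrowed. The relation between holonomy perturbations
and Hamiltonians is in \cite{DS}; see also \cite{Bai}. Daemi and Scaduto
\cite{DSc} use it to obtain rank inequalities without an Atiyah--Floer
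isomorphism. Difference functions come from the theory of generating families
\cite{Tr}, and the uniqueness of sheaf quantizations \cite{GKS} suggested that
critical values in families should determine a Floer complex. Bounding a
multiplier by the action is an idea of Cieliebak and Frauenfelder \cite{CF}. The
use of compression bodies follows Wehrheim and Woodward \cite{WW}. Lemma
\ref{cyclic} and Proposition \ref{compose} are due to Fukaya \cite{Fu1,Fu2}, the
latter building on Lekili and Lipyanskiy \cite{LL}; we include short proofs. As
in \cite{Fu1,LL,DFL1}, a chain map is shown to be invertible by examining its
energy zero part.

Sections \ref{review}--\ref{glueemb} prove Theorem \ref{embedded}. Sections
\ref{unobs} and \ref{glueimm} deduce Theorem \ref{main}.

\section{Chern--Simons functional and symplectic action: review}\label{review}

Call a closed oriented surface with an $SO(3)$ bundle \emph{odd} if $w_2$ is
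nonzero on each component. Cohomology at a flat connection has coefficients in
the adjoint bundle. On an odd surface $\Sigma$ a flat connection has
$H^0=H^2=0$, and its determinant one stabilizer is $\pm1$ on each component. The
space $R(\Sigma)$ is a closed connected symplectic manifold.

Let $N$ be a compact oriented 3-manifold with odd boundary and no closed
component. Call $N$ \emph{regular} if $H^2(N)=0$ at every flat connection. This
is the transversality assumed in the introduction. By duality,
$H^1(N)\to H^1(\partial N)$ is then injective with Lagrangian image.

\begin{situ}\label{situ}
$Y=Y_0\cup([0,1]\times\Sigma)\cup Y_1$ is a closed connected oriented Riemannian
3-manifold with an $SO(3)$ bundle. The surface $\Sigma$ is odd, $Y_0$ and $Y_1$
are regular, and $L_i=R(Y_i)$ is embedded in $X=R(\Sigma)$. We assume
$L_i\neq\emptyset$, since otherwise both complexes vanish.
\end{situ}

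Let $\mathcal G$ be the gauge group described in the introduction and
$\mathcal B$ the space of connections modulo $\mathcal G$. A loop in
$\mathcal B$ defines a bundle on $S^1\times Y$. Its class $w_2$ has an integral
lift $w+\theta\cup\zeta$ with $w\in H^2(Y;\Z)$, $\theta\in H^1(S^1;\Z)$ and
$\zeta$ dual to a union of components of $\Sigma$. The square of this lift is
even, so $p_1$ is even. The ASD operator has index $-2p_1$. We scale the inner
product on $so(3)$ so that the Chern--Simons functional $\cs$ drops by $-p_1/2$
along the loop. Thus $\cs$ takes values in $\R/\Z$, and the index of a loop is
four times its drop. The same inner product defines the symplectic form $\omega$.

Let $\mathcal P$ be the space of $L^2_1$ paths $\gamma:[0,1]\to X$ from $L_0$ to
$L_1$. Suppose a connection $A$ is flat on $Y_0$, on $Y_1$ and on each
$\{s\}\times\Sigma$. Writing $A=a(s)+\phi(s)ds$ on the collar, we obtain a path
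$\gamma(s)=[a(s)]$. Every smooth path which is constant near its ends arises in
this way. Since the $L_i$ are embedded, $\gamma$ determines $A$ modulo
$\mathcal G$ up to a change of $\phi$. The formula
$d\cs_A(\alpha)=\int\langle F_A\wedge\alpha\rangle$ shows that
$\act(\gamma):=\cs(A)$ is independent of $\phi$, and that
\[
d\act_\gamma(\xi)=\int_0^1\omega(\partial_s\gamma,\xi)\,ds.
\]
(This fixes the sign of $\omega$.) So $\act$ extends to the symplectic action
$\mathcal P\to\R/\Z$.

Lift the bundle to $SU(2)$ away from one point in each component of $\Sigma$.
Traces of holonomies separate the points and tangent vectors of $X$, so finitely
many of them give an embedding $\iota:X\to\R^m$. Thicken each loop to an
immersed annulus, and average the trace over the parallel loops with a bump
function. This extends $\iota$ to a bounded gauge invariant function
$h=(h_1,\dots,h_m)$ of all connections on $\Sigma$. For a connection $A$ on $Y$,
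let $h(A)$ denote the function $s\mapsto h(A|_{\{s\}\times\Sigma})$.

Put $\mathcal V=C_c^\infty((0,1);\R^m)$. Unmarked norms and inner products are
those of $L^2$. For $v\in\mathcal V$ define
\[
\cs_v(A)=\cs(A)+\langle v,h(A)\rangle,\qquad
\act_v(\gamma)=\act(\gamma)+\langle v,\iota\gamma\rangle .
\]
The term $\langle v,h(A)\rangle$ is a linear combination of
$\mathcal G$-invariant cylinder functions in the sense of
\cite[Section 3.2]{KM1}. The critical points of $\act_v$ are the \emph{chords}
of $v$, that is, the solutions in $\mathcal P$ of
\[
\partial_s\gamma=\sum_j v_j(s)V_j(\gamma),
\]
where $V_j$ is the Hamiltonian vector field of $\iota_j$. Gradients on
$\mathcal P$ are taken using a family $J_s$ of compatible almost complex
structures. Let $H_\gamma$ be the Hessian of $\act_v$, and $H_A$ the Hessian of
$\cs_v$ on the Coulomb slice.

\begin{lem}\label{chords}
Let $v,w\in\mathcal V$.
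\begin{enumerate}
\item There is a bijection $\gamma\mapsto A=A_{v,\gamma}$ from the chords of $v$
to the critical points of $\cs_v$ in $\mathcal B$. The stabilizer of $A$ is
trivial, $h(A)=\iota\gamma$, and $\cs_v(A)=\act_v(\gamma)$.
\item The solutions of $H_A\alpha+dh^*w=0$ correspond bijectively to those of
$H_\gamma\xi+d\iota^*w=0$, and $dh(\alpha)=d\iota(\xi)$ for corresponding
solutions.
\end{enumerate}
\end{lem}

\begin{proof}
The perturbation depends only on the restrictions $a(s)$. So $A$ is critical if
and only if it is flat on $Y_0$ and $Y_1$ and
\[
F_{a(s)}=0,\qquad \partial_sa-d_a\phi=\sum_j v_j(s)\widetilde V_j(a).
\]
Here $\widetilde V_j$ is the Hamiltonian vector field of $h_j$. By gauge
invariance it is tangent to the flat connections and projects to $V_j$. Hence
$[a(s)]$ is a chord. Conversely, lift a chord to a path $a(s)$ of flat
connections. The second equation has a unique solution $\phi$, because
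$H^0(\Sigma)=0$. The endpoints extend uniquely over $Y_0$ and $Y_1$, and
$\mathcal G$ absorbs the signs $\pm1$ in the gluing. An element of the stabilizer
is parallel and is trivial on $\Sigma$, so it is trivial. This proves (1).

For (2), apply the same argument to the linearized equations. Unique extension
over $Y_i$ now holds because $H^1(Y_i)$ maps isomorphically onto $TL_i$.
\end{proof}

In particular $H_A$ is invertible exactly when $H_\gamma$ is. We call $v$
\emph{nondegenerate} if this holds at all of its chords. Fix a nondegenerate
$v_0$, with $v_0=0$ if $L_0$ is transversal to $L_1$. (Arbitrarily small ones
exist by Sard's theorem; see Section \ref{difference}.) Its finitely many chords
are denoted by $x,y,\dots$, and we put $A_x=A_{v_0,x}$. By the formula for
loops, there are real numbers $c(x)$ such that the ASD operator along a path
from $A_x$ to $A_y$, on which $\cs_{v_0}$ drops by $E$, has index
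\begin{equation}\label{index}
4E+c(x)-c(y).
\end{equation}

We use the following standard facts. See \cite{Do}, \cite[Section 3]{KM1} and
\cite[Section 5.1]{KM2} for instantons, and \cite{Oh} for strips.
\begin{enumerate}
\item[(a)] Cylinder functions separate tangent vectors at connections with
trivial stabilizer. The gradient of a cylinder function is bounded in $L^\infty$
and is smooth on $L^2_k$ for $k\ge3$. Its first and second derivatives are
bounded as maps $L^2\to L^2$ and $L^4\times L^4\to L^2$. (The last two bounds
follow from H\"older's inequality, since derivatives of holonomy are iterated
line integrals.)
\item[(b)] A sequence of solutions of bounded energy, of the perturbed ASD
equation on $\R\times Y$ or of Floer's equation, has a subsequence converging to
a broken solution away from finitely many points, at each of which energy is
lost. It suffices that the coefficients of the perturbation be uniformly bounded
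and uniformly Lipschitz in time. (For strips, apply \cite{IS} to the graphs.)
\item[(c)] At a nondegenerate critical point, solutions of finite energy decay
exponentially and regular solutions can be glued. All trajectories of
$\act_{v_0}$ are regular for generic $J_s$, which we fix. All trajectories of
$\cs_{v_0}+f_0$ are regular for a suitable arbitrarily small perturbation $f_0$,
which vanishes near the critical points and creates no new ones.
\end{enumerate}
Both Floer complexes are free over $\Lambda_0$ on the chords of $v_0$. Their
differentials count trajectories of index one with weight $T^E$, where $E$ is
the drop of the functional. Corollary \ref{monotone} supplies the monotonicity
needed on the symplectic side.

\section{The difference functional}\label{difference}

Put $\rho(v)=1+\|v\|$, and let $|t|_\Z$ be the distance from $t$ to $\Z$. For a
finite dimensional subspace $P\subset\mathcal V$, let $\Pi$ be the orthogonal
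projection from $L^2$ to $P$. The point of the next lemma is that $C_0$ depends
on neither $R$ nor $P$, and that \eqref{keyineq} is linear in $\rho$.

\begin{lem}\label{key}
There is a constant $C_0$ with the following property. For every $R$ there is a
finite dimensional $P\subset\mathcal V$ such that, for all $v\in\mathcal V$ with
$\rho(v)\le2R$:
\begin{enumerate}
\item the map $\gamma\mapsto\Pi\iota\gamma$ is injective on the chords of $v$,
and $\Pi\,d\iota$ is injective on $\ker H_\gamma$ for each chord $\gamma$;
\item any two chords $\gamma_0,\gamma_1$ of $v$ satisfy
\begin{equation}\label{keyineq}
|\act_v(\gamma_1)-\act_v(\gamma_0)|_\Z^{1/2}
\le C_0\,\rho(v)\,\|\Pi(\iota\gamma_1-\iota\gamma_0)\|.
\end{equation}
\end{enumerate}
The same holds for every larger $P$.
\end{lem}

\begin{proof}
Constants $C$ depend only on $X,L_0,L_1$ and $\iota$. Let $u$ be either
$\iota\gamma_1-\iota\gamma_0$, or $d\iota(\xi)$ with $\xi\in\ker H_\gamma$.
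Extend the $V_j$ to compactly supported vector fields on $\R^m$. The chord
equation or its linearization gives $|\partial_su|\le C|v||u|$. Therefore
\[
\|u\|_\infty^2\le\|u\|^2+2\int|u||\partial_su|\le(1+C\|v\|)\|u\|\|u\|_\infty ,
\]
and so
\begin{equation}\label{sup}
\|u\|_\infty\le C\rho\|u\|,\qquad \|\partial_su\|\le C\rho^2\|u\|.
\end{equation}
The set of all $u$ with $\|u\|=1$ and $\|\partial_su\|\le4CR^2$ is precompact in
$L^2$, and $\mathcal V$ is dense. So we can choose $P$ with
$\|\Pi u\|\ge\frac12\|u\|$ on this set. This proves (1). For (2) it remains to
show, with $u=\iota\gamma_1-\iota\gamma_0$, that
\begin{equation}\label{quad}
|\act_v(\gamma_1)-\act_v(\gamma_0)|_\Z\le C\rho^2\|u\|^2 .
\end{equation}

Choose metrics $g_s$ on $X$ such that $L_i$ is totally geodesic for $g_i$. For
$p,q\in X$ with $|\iota p-\iota q|\le r_0$, let $t\mapsto e(s,t,p,q)$ be the
short $g_s$-geodesic from $p$ to $q$. Since $L_i$ is embedded, we can fix
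$r_0>0$ so small that $e(i,t,p,q)\in L_i$ whenever $p,q\in L_i$.

If $\|u\|_\infty>r_0$, then \eqref{quad} follows from \eqref{sup}, because its
left side is at most $\frac12$. Otherwise
$\gamma_t(s)=e(s,t,\gamma_0(s),\gamma_1(s))$ is a path in $\mathcal P$. Since
$e(s,t,p,p)=p$, the expressions
\[
\partial_te,\qquad \partial_se,\qquad
\partial_pe\cdot V_j(p)+\partial_qe\cdot V_j(q)-V_j(e)
\]
vanish when $p=q$. Hence $|\partial_t\gamma_t|\le C|u|$ and
$|\partial_s\gamma_t-\sum v_jV_j(\gamma_t)|\le C(1+|v|)|u|$. By \eqref{sup},
\[
\Big|\frac d{dt}\act_v(\gamma_t)\Big|\le C\int(1+|v|)|u|^2
\le C\rho\|u\|\|u\|_\infty\le C\rho^2\|u\|^2 .\qedhere
\]
\end{proof}

Let $\gamma$ be a chord of $v\in\mathcal V$ and $A=A_{v,\gamma}$. For a linear
map $Q:U\to\mathcal V$ from a finite dimensional Euclidean space, define the
self-adjoint operator
\[
\mathcal H_Q(\alpha,\xi,w)=\big(H_A\alpha+dh^*Qw,\ -H_\gamma\xi-d\iota^*Qw,\
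Q^*(dh(\alpha)-d\iota(\xi))\big).
\]
Call $Q$ \emph{sufficient} at $(v,\gamma)$ if $Q^*d\iota$ is injective on
$\ker H_\gamma$. At a nondegenerate chord every $Q$ is sufficient. By Lemma
\ref{key}, on any compact family of pairs $(v,\gamma)$ some $Q$ is sufficient
throughout.

\begin{lem}\label{kernel}
If $Q$ is sufficient, the map $(\xi,w)\mapsto H_\gamma\xi+d\iota^*Qw$ is onto.
Its kernel has dimension $\dim U$, and Lemma \ref{chords} (2) identifies this
kernel with $\ker\mathcal H_Q$.
\end{lem}

\begin{proof}
The map has index $\dim U$, and its cokernel is
$\ker H_\gamma\cap\ker Q^*d\iota=0$. The first two components of
$\mathcal H_Q(\alpha,\xi,w)$ vanish exactly when $(\xi,w)$ is in its kernel and
$\alpha$ corresponds to some $\xi'\in\xi+\ker H_\gamma$. The third component is
then $Q^*d\iota(\xi'-\xi)$, which vanishes only if $\xi'=\xi$.
\end{proof}

We can now recover the known equality of spectral flow and Maslov index (compare
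\cite{DS,DFL1}).

\begin{cor}\label{monotone}
Formula \eqref{index} also gives the index of Floer's operator along a path in
$\mathcal P$ from $x$ to $y$ on which $\act_{v_0}$ drops by $E$. Every loop in
$\mathcal P$, and every disk with boundary on $L_0$ or $L_1$, has integral area
and Maslov index four times its area.
\end{cor}

\begin{proof}
Deform the path to a smooth family $\gamma_t$ of paths which are constant near
their ends. Since the $V_j$ span $TX$, each $\gamma_t$ is a chord of some
$v^t\in\mathcal V$ depending smoothly on $t$. The set of $v$ having a given
chord is convex, so we may arrange that $v^t=v_0$ at both ends. We call such a
family a \emph{path of chords}. Along it $\cs_{v^t}$ and $\act_{v^t}$ have the
same drop.

Choose $Q$ sufficient along the path. Switch $Q$ on linearly at $x$, follow the
path, and switch $Q$ off at $y$. By Lemma \ref{kernel} the kernel of
$\mathcal H$ has constant dimension, so there is no spectral flow. This path of
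operators is homotopic, relative to its ends, to $H_A\oplus-H_\gamma\oplus0$.
Hence $H_A$ and $H_\gamma$ have the same spectral flow, and the two indices agree
\cite{RS}. For loops the argument is the same, without the switching. Finally,
since $X$ is connected, a disk gives a loop in $\mathcal P$ with the same area
and Maslov index.
\end{proof}

Choose a positive integer $E_0$ such that $E\le E_0-1$ whenever \eqref{index} is
at most $1$. Put
\[
\rho_0=\rho(v_0)+1,\qquad R=2\rho_0\exp\big((6C_0+4)E_0\big),
\]
and fix $P\ni v_0$ as in Lemma \ref{key}. On $\mathcal B\times\mathcal P\times P$
define
\[
\F(A,\gamma,v)=\cs_v(A)-\act_v(\gamma)\in\R/\Z .
\]
Its gradient in $v$ is $\Pi(h(A)-\iota\gamma)$. By Lemmas \ref{chords} and
\ref{key} (1), its critical set in the region $\rho<2R$ is
\[
\mathcal C=\{(A_{v,\gamma},\gamma,v)\mid v\in P,\ \rho(v)<2R,\
\gamma\text{ a chord of }v\},
\]
and $\F=0$ there. Apply Lemma \ref{kernel} to the inclusion of $P$. It shows
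that $\mathcal C$ is a manifold of dimension $\dim P$ whose tangent space is the
kernel of the Hessian. Thus $\F$ is Morse--Bott. (This holds for any $R$ and $P$
as in Lemma \ref{key}. The regular values of $\mathcal C\to P$ are the
nondegenerate $v$, which gives the existence of $v_0$.)

Let $G$ be the norm of the gradient of $\F$ in the variables $(A,\gamma)$, and
put
\[
D=\|\Pi(h(A)-\iota\gamma)\|,\qquad \sigma=|\F|_\Z^{1/2}\le1 .
\]

\begin{lem}\label{loj}
In the region $\rho\le R$ the following hold.
\begin{enumerate}
\item There is $C_1\ge1$ such that $\sigma\le C_1(G+D)$.
\item For each $\eta>0$ there is $\kappa\in(0,1]$ such that
$\sigma\le2C_0\rho D+G/\kappa$ wherever $\sigma\ge\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that a sequence with $G\to0$ has a subsequence converging in
$L^2_1$ to a point $(A_{v,\gamma_1},\gamma_0,v)$, where $\gamma_0$ and
$\gamma_1$ are chords of $v$. We may assume that the $v_n$ converge. For the
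paths the claim follows from the Arzel\`a--Ascoli theorem and the equation. By
(a), the curvatures of the $A_n$ are bounded in $L^2$. Uhlenbeck's theorem in
dimension three gives, modulo gauge, a limit $A$ weakly in $L^2_1$ and strongly
in $L^4$. By (a) again, $A$ is critical and $F_{A_n}\to F_A$ in $L^2$. In Coulomb
gauge relative to $A$, the elliptic estimate then gives convergence in $L^2_1$.

If (2) fails, there is a sequence with $\sigma\ge\eta$ and
$\sigma>2C_0\rho D+nG$. Then $G\to0$. At the limit, \eqref{keyineq} gives
$\sigma\ge2C_0\rho D\ge2\sigma$, which contradicts $\sigma\ge\eta$.

If (1) fails, there is a sequence $z_n$ with $\sigma>n(G+D)$. A subsequence
converges to a point of $\mathcal C$. Near that point the gradient of $\F$ is a
$C^1$ map $L^2_1\to L^2$, by (a). Its derivative is Fredholm with kernel
$T\mathcal C$. Hence the $L^2_1$ distance $d$ from $z_n$ to $\mathcal C$ is at
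most $C(G+D)$. Taylor's formula gives $\sigma^2\le Cd^2$, a contradiction.
\end{proof}

Take $\eta=1/(8C_1)$ and fix $0<\ve\le\kappa^2$. Let $\chi:\R\to[0,1]$ be smooth,
equal to $0$ for $\tau\le0$ and to $1$ for $\tau\ge1$. A dot denotes
$\partial_\tau$. Our equation is
\begin{equation}\label{flow}
\dot A=-\nabla\cs_v(A),\qquad \dot\gamma=\nabla\act_v(\gamma),\qquad
\dot v=-\ve\chi(\tau)\,\Pi(h(A)-\iota\gamma).
\end{equation}
The first equation is the perturbed ASD equation in temporal gauge. The second
is Floer's equation with time reversed. Along a solution we lift $\F$ to $\R$.
Then
\[
-\dot\F=G^2+\ve\chi D^2 .
\]

\begin{prop}\label{bound}
Consider a solution of \eqref{flow} on $[0,\tau_1]$ with $\rho(v(0))\le\rho_0$,
along which $\F$ drops by at most $E_0$. Then $\rho(v)\le R/2$ throughout.
\end{prop}

\begin{proof}
By continuity we may assume $\rho\le R$ on the interval. We have
$\|\dot v\|=\ve\chi D$. Where $\sigma\ge\eta$, Lemma \ref{loj} (2) gives
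\[
\sigma\|\dot v\|\le2C_0\rho\,\ve\chi D^2+\sqrt{\ve\chi}\,DG
\le(2C_0+1)\rho\,(-\dot\F).
\]
Where $\sigma<\eta$, Lemma \ref{loj} (1) gives
$\sigma\|\dot v\|\le2C_1(-\dot\F)$. The times with $\sigma=0$ and $\dot\F\ne0$
are isolated, and $\dot v=0$ wherever $\dot\F=0$. So we may divide by
$\rho\sigma$ and integrate with respect to $t=\F$. The integral of
$|t|_\Z^{-1/2}$ over a period is $2\sqrt2<3$, and its integral over
$|t|<\eta^2$ is $4\eta$. Therefore
\[
\log\frac{\rho(v(\tau))}{\rho(v(0))}\le\int\frac{\|\dot v\|}{\rho}
\le\big(3(2C_0+1)+8C_1\eta\big)E_0=(6C_0+4)E_0 .\qedhere
\]
\end{proof}

\section{Gluing isomorphism: the embedded case}\label{glueemb}

To achieve transversality we perturb \eqref{flow} at negative times:
\begin{equation}\label{pert}
\begin{aligned}
\dot A&=-\nabla(\cs_v+p_\tau)(A),\qquad
\dot\gamma=\nabla(\act_v+q_\tau)(\gamma),\\
\dot v&=-\ve\chi(\tau)\,\Pi(h(A)-\iota\gamma)+\nu(\tau).
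\end{aligned}
\end{equation}
Here $p_\tau$ is a holonomy perturbation, equal to $f_0$ for $\tau\le-3$ and to
$0$ for $\tau\ge-1$. The term $q_\tau$ is the integral along $\gamma$ of a
Hamiltonian depending on $(\tau,s)$, and $\nu$ takes values in $P$. Both are
supported in $-2<\tau<-1$. The perturbations $f_0,p,q,\nu$ are chosen after
$\ve$, and are as small as we please.

\begin{defn}
For $E\le E_0-1$, let $\mathcal M(x,y;E)$ be the set of gauge equivalence
classes of solutions $z=(A,\gamma,v)$ of \eqref{pert} on $\R$ such that:
\begin{enumerate}
\item $z$ converges to $(A_x,y,v_0)$ as $\tau\to-\infty$;
\item $z$ converges to some point of $\mathcal C$ as $\tau\to+\infty$;
\item the total drop of $\F$ is $E$.
\end{enumerate}
\end{defn}

Thus $E\in\act_{v_0}(x)-\act_{v_0}(y)+\Z$. For $\tau\le-3$ we have $v=v_0$, and
the system consists of the two equations which define the differentials, without
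coupling. Differentiating $\F+p_\tau-q_\tau$ gives
\begin{multline}\label{energy}
\int_\R\big(\|\dot A\|^2+\|\dot\gamma\|^2+\ve\chi D^2\big)d\tau\\
=E+\int_{-3}^{-1}\big((\partial_\tau p)(A)-(\partial_\tau q)(\gamma)
+\langle\nu,h(A)-\iota\gamma\rangle\big)d\tau .
\end{multline}
The last integral tends to zero with the perturbations, uniformly in $z$. So
Proposition \ref{bound} applies, and $\rho(v)\le R/2$ on every solution. Since
$h$ is bounded, $v$ is also uniformly Lipschitz. Solutions are smooth, by
alternating elliptic regularity for $(A,\gamma)$ with the equation for $v$.

\begin{lem}\label{decay}
A solution of \eqref{flow} on $[1,\infty)$ with finite energy and $\rho\le R$
converges exponentially, with all derivatives, to a point of $\mathcal C$. The
convergence is uniform among solutions whose energy on a given half-line is
sufficiently small.
\end{lem}

\begin{proof}
The function $\F$ decreases to a limit, and $G+D\to0$ along a sequence of times.
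By Lemma \ref{loj} (1) the limit is an integer, say $0$. Once $\F\le\frac12$, the
same inequality gives
\[
-\dot\F\ge\ve(G^2+D^2)\ge\ve\F/(2C_1^2).
\]
So the energy on $[\tau,\infty)$ decays exponentially at a uniform rate. On
intervals of small energy there is no bubbling, so $z$ is bounded in every $C^k$
modulo gauge. Since $\dot z$ solves the linearized equation and $d_A^*\dot A=0$,
its $C^k$ norms are bounded by its $L^2$ norm on a larger interval. Now
integrate in $\tau$.
\end{proof}

We use the usual Fredholm setting for a Morse--Bott end. At $+\infty$ we take
Sobolev spaces with a small exponential weight, and let the limit vary in
$\mathcal C$. We regard $v$ as a function on $[-2,\infty)$ with $v(-2)=v_0$.
After gauge fixing, the linearization is the direct sum of the ASD operator,
Floer's operator and $\partial_\tau$, plus terms which are bounded and of finite
rank on each time slice. Its limit at $+\infty$ is self-adjoint once the metric
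on $P$ is rescaled. So it is Fredholm, and its index is given by spectral flow
\cite{RS}.

\begin{lem}\label{regular}
For generic small perturbations, $\mathcal M(x,y;E)$ is regular, of dimension
$4E+c(x)-c(y)$.
\end{lem}

\begin{proof}
\emph{Index.} Choose a path of chords from $(v(\infty),\gamma(\infty))$ to
$(v_0,y)$ which is homotopic in $\mathcal P$ to the reverse of $\gamma(\tau)$.
Choose $Q:U\to\mathcal V$ sufficient along it. Adding $U$ to $P$ as an uncoupled
summand does not change the index, because $\partial_\tau$ is invertible on
functions which vanish at $-2$ and have a free limit at $+\infty$.

Now extend the path of operators at its positive end: switch on $Q$, follow the
path of chords, and switch off the coupling to $P\oplus U$. By Lemma
\ref{kernel} the kernel has constant dimension along the extension, so the index
is unchanged. The remaining coupling is a compact perturbation, and we remove it.
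What is left is the sum of $\partial_\tau$, Floer's operator along a contractible
loop at $y$, and the ASD operator along a path from $A_x$ to $A_y$. Since $\F$ is
constant on the extension, this last path has drop $E$. So the index is
\eqref{index}.

\emph{Regularity.} Each $A(\tau)$ has trivial stabilizer. Indeed, a gauge
transformation fixing one slice fixes all of them, by unique continuation, and
hence fixes $A_x$. Let $(\alpha,\xi,w)$ be in the cokernel of the linearized
equation and orthogonal to all variations of $(p,q,\nu)$. Varying the $d\tau$
component of the connection gives $d_{A(\tau)}^*\alpha(\tau)=0$. By (a), varying
$p$ then gives $\alpha=0$ for $-2<\tau<-1$. Varying $q$ and $\nu$ gives $\xi=0$
and $w=0$ there.

On compact intervals the adjoint equation has the form
$\dot\zeta=(\mathcal D+B(\tau))\zeta$, with $\mathcal D$ a fixed self-adjoint
operator and $B$ bounded. A solution of such an equation which vanishes at one
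time vanishes identically \cite[Section 7.1]{KM3}. So the universal
linearization is onto, and the Sard--Smale theorem applies.
\end{proof}

\begin{lem}\label{compact}
The spaces $\mathcal M(x,y;E)$ of dimension zero are finite. Those of dimension
one are compactified by adding as boundary the following pairs, of total energy
$E$:
\begin{enumerate}
\item an instanton of index one from $x$ to $x'$, and a point of a zero
dimensional space $\mathcal M(x',y;E')$;
\item a point of a zero dimensional space $\mathcal M(x,y';E')$, and a strip of
index one from $y'$ to $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a sequence $z_n$ in a space of dimension $d\le1$. The $v_n$ are uniformly
bounded and uniformly Lipschitz, so we may assume that they converge locally
uniformly. Now apply (b) to $A_n$ and to $\gamma_n$ separately. The functions
$\Pi(h(A_n)-\iota\gamma_n)$ are bounded and converge at all but finitely many
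times. So the equation for $v$, in integral form, passes to the limit.

By Lemma \ref{decay} the limit is a point of some $\mathcal M(x',y';E')$. At
$-\infty$ we also obtain a chain of instantons from $x$ to $x'$ and a chain of
strips from $y'$ to $y$. Let $E_i$ and $d_i\ge1$ be the energies and indices of
their nonconstant members, and put
\[
\ell=E-E'-\sum E_i .
\]
The last term of \eqref{energy} passes to the limit by dominated convergence.
Hence $\ell$ is the energy lost to bubbles or to $\tau=+\infty$, and $\ell\ge0$.
Each energy agrees modulo $\Z$ with the corresponding difference of critical
values, so $\ell$ is an integer. Formula \eqref{index} holds for all three kinds
of solution, and therefore
\[
d=\dim\mathcal M(x',y';E')+\sum d_i+4\ell .
\]
It follows that $\ell=0$, and that there are at most $d$ nonconstant members.
By Lemma \ref{decay} the convergence at $+\infty$ holds in the weighted norms.
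The only remaining degeneration is a single breaking at $-\infty$. There the
equations are uncoupled and the limits are nondegenerate, so by (c) each broken
pair is the limit of exactly one end.
\end{proof}

\begin{lem}\label{low}
For small perturbations, $\mathcal M(x,y;E)$ is empty if $E<0$, or if $E=0$ and
$x\ne y$. The space $\mathcal M(x,x;0)$ is one point.
\end{lem}

\begin{proof}
The possible values of $E$ form a closed discrete set, so \eqref{energy} excludes
$E<0$. Consider solutions with $E=0$ for a sequence of perturbations tending to
zero. Their energies tend to zero, so there is neither bubbling nor breaking.
They converge to a constant solution of \eqref{flow} with $D=0$. This is
$(A_x,y,v_0)$, and $x=y$ by Lemma \ref{key} (1).

By the implicit function theorem, it remains to check that this constant
solution is regular. Its index is zero. Let $\zeta=(\alpha,\xi,w)$ be in the
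kernel and let $\mathcal H$ be the Hessian of $\F$. The function
$\frac12\langle\mathcal H\zeta,\zeta\rangle$ tends to zero at both ends, and its
derivative is
\[
-\|\dot\alpha\|^2-\|\dot\xi\|^2-\ve\chi\|\Pi(dh(\alpha)-d\iota(\xi))\|^2 .
\]
So $\zeta$ is constant. It vanishes at $-\infty$, and hence is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedded}]
Summing over the zero dimensional spaces, put
\[
\Phi(x)=\sum_{y,E}\#\mathcal M(x,y;E)\,T^E\,y .
\]
By Lemma \ref{compact} this is a chain map from the instanton complex to the
Lagrangian one. By Lemma \ref{low} it is defined over $\Lambda_0$ and
$\Phi\equiv\mathrm{id}$. So it is an isomorphism. It preserves the relative
gradings because it counts solutions of index zero. The sum is finite, so we may
also put $T=1$. Every term of $\Phi-\mathrm{id}$ has $c(y)-c(x)=4E>0$, so $\Phi$
remains invertible.

Finally let $v_0=0$. Any two sets of choices are joined by a finite chain of
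one-parameter families of the following kinds.
\begin{enumerate}
\item Vary $\chi$ or the small perturbations $p,q,\nu$, or decrease $\ve$.
\item Enlarge $P$ to $P'$. To do so put $v=(\Pi+t(\Pi'-\Pi))w$ with $w\in P'$
and $0\le t\le1$, and use the gradient in $w$. At $t=0$ the new variables
decouple. Proposition \ref{bound} persists, since $\|\dot v\|\le\|\dot w\|$ and
$D$ only increases. Its proof also bounds $w$.
\item With $P$ large, pass from $h$ to another choice $h'$ through $(h,th')$ and
$(th,h')$.
\end{enumerate}
By compactness of the parameter interval, the constants of Section
\ref{difference} can be taken uniform in each family. The lemmas above then
apply to the parametrized spaces, and the solutions of index $-1$ define a chain
homotopy over $\Lambda_0$. The same argument, with the change made in the region
$\tau\le-3$, shows that $\Phi$ commutes up to homotopy with the continuation maps
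for the metric, $J_s$ and $f_0$.
\end{proof}

\section{Unobstructedness of the space of flat connections}\label{unobs}

From now on the symplectic manifolds are spaces $R(\Sigma)$ of odd surfaces.
Lagrangian submanifolds are closed and immersed, with clean self-intersections
and clean mutual intersections. An \emph{object} is a pair $\bL=(L,b)$, where
$b\equiv0$ and $\sum_k\m_k(b,\dots,b)=0$. Two objects on the same $L$ are
\emph{gauge equivalent} if $CF(\bL,\bL')$ contains a cycle congruent to the unit.
Multiplication by such a cycle is an isomorphism of Floer complexes which is
$\equiv\mathrm{id}$. A \emph{diagonal} is a Lagrangian submanifold
$\Delta=R(S\times[0,1])$ of $Z=R(-S)\times R(S)$, for an odd surface $S$.

\begin{conds}\label{floer}
Immersed Lagrangian Floer theory over $\Z_2$ has the following properties.
\begin{enumerate}
\item (Existence.) A finite collection of Lagrangian submanifolds of $X$ spans a
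gapped unital filtered $A_\infty$ category with
\[
CF(L,L')=H^*(L\times_XL';\Z_2)\otimes\Lambda_0,\qquad \m_0\equiv0,\quad
\m_1\equiv0 .
\]
It is independent of choices, up to isomorphisms $\equiv\mathrm{id}$ which are
unique up to homotopy. Modulo $\Lambda_+$, the product $\m_2$ is given by the
constant triangles, wherever these are Fredholm regular. Curves of Maslov index
$\mu$ contribute to $\m_k$ in degree $2-k-\mu$. For a transversal embedded
monotone pair of minimal Maslov number at least $4$, one recovers Oh's complex.
\item (K\"unneth theorem.) For a diagonal $\Delta$, the assignment
$L\mapsto\Delta\times L$ extends to a filtered $A_\infty$ functor $\mathfrak k$
with $\mathfrak k_0=0$ and with $\mathfrak k_1$ congruent to pull-back. There is
an isomorphism of complexes
\[
CF(\Delta\times\bL,\Delta\times\bL')\cong H^*(\Delta;\Z_2)\otimes CF(\bL,\bL')
\]
congruent to the classical one. Multiplying an object by two diagonals in either
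order, or by their product, gives gauge equivalent objects.
\end{enumerate}
\end{conds}

Part (1) is the combination of \cite{AJ} with \cite{FOOO1,FOOO2} invoked in
\cite[Section 2]{Fu1}. Neither part involves instantons.

\begin{lem}\label{triangle}
Consider constant triangles for a triple $(L_0,L_1,L_2)$, parametrized by a
clean triple intersection $I$. Suppose that at each point of $I$ one of the three
tangent spaces is the sum of its intersections with the other two. Then these
triangles are regular. So their contribution to $\m_2$ is the cup product on $I$
followed by push-forward to $L_0\times_XL_2$.
\end{lem}

\begin{proof}
By the energy identity, the kernel of the linearized operator is $TI$ for every
compatible complex structure. So it suffices to check surjectivity for one of
them. Any triple of Lagrangian subspaces splits into triples of lines in planes.
By hypothesis two of the lines coincide in each plane. Each summand is therefore
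the operator of a constant strip or a constant disk, which is onto.
\end{proof}

The next lemma is \cite[Proposition 3.5]{Fu1}.

\begin{lem}\label{cyclic}
Let $(\mathcal N,\n)$ be a gapped right module over a gapped filtered $A_\infty$
algebra $(C,\m)$. Suppose that $\one\in\mathcal N$ satisfies $\n_0(\one)\equiv0$,
and that $\n_1(\one;\cdot):C\to\mathcal N$ is invertible. Then there is a unique
$b\equiv0$ with $d^b\one:=\sum_k\n_k(\one;b,\dots,b)=0$, and it is a bounding
cochain.
\end{lem}

\begin{proof}
Identify $C$ with $\mathcal N$ by $\n_1(\one;\cdot)$. The equation reads
$b=\n_0(\one)+\sum_{k\ge2}\n_k(\one;b,\dots,b)$. For all small $\lambda>0$ the
right side is a $T$-adic contraction of $T^\lambda C$, so there is a unique
solution. Put $r=\sum_k\m_k(b,\dots,b)$. The module relation gives
\[
0=d^bd^b\one+\sum\n(\one;b,\dots,b,r,b,\dots,b)=(\mathrm{id}+O(T^\lambda))\,r .
\]
Hence $r=0$.
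\end{proof}

Let $K\subset Z\times X$ be an embedded Lagrangian submanifold with $\m_0=0$,
regarded as an object with $b=0$. Suppose that $K$ is transversal to
$\Delta\times X$, and let $L=K\times_Z\Delta$, which is immersed in $X$. For any
$L'$ we have
\[
K\times_{Z\times X}(\Delta\times L')=L\times_XL' ,
\]
and the left side is clean if the right side is. So $CF(K,\Delta\times L')$ and
$CF(L,L')$ have the same underlying module. For $L'=L$, let $\one$ be the degree
zero class of the diagonal $L\subset L\times_XL$. We say that $\bL=(L,b)$ is
\emph{adapted} to $K$ if $CF(K,\Delta\times\bL)$ contains a cycle $e\equiv\one$.

\begin{prop}\label{compose}
The objects adapted to $K$ form exactly one gauge equivalence class. If $\bL$ is
adapted, then for each object $\bL'$ there are isomorphisms of complexes
\[
CF(\bL,\bL')\cong CF(K,\Delta\times\bL'),\qquad
CF(\bL',\bL)\cong CF(\Delta\times\bL',K),
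\]
both $\equiv\mathrm{id}$.
\end{prop}

\begin{proof}
Along the support of $\one$, the space $T\Delta\times TL$ is the sum of
$T\Delta\times0$ and of its intersection with $TK$. So Lemma \ref{triangle}
applies to $(K,\Delta\times L,\Delta\times L')$ and to the reversed triple, with
$I=L\times_XL'$. It gives
\begin{equation}\label{unit}
\m_2(\one,\mathfrak k_1y)\equiv y,\qquad \m_2(\mathfrak k_1y,\one)\equiv y .
\end{equation}

Since $\m_0=0$ for $K$, the functor $\mathfrak k$ makes $CF(K,\Delta\times L)$ a
right module over $CF(L)$. By \eqref{unit}, Lemma \ref{cyclic} produces an adapted
object. The same lemma for left modules produces an object $\overline\bL$ on $L$
and a cycle $\bar e\equiv\one$ in $CF(\Delta\times\overline\bL,K)$.

Let $\bL$ be any adapted object, with cycle $e$. The product $\bar e\cdot e$ is a
cycle in $CF(\Delta\times\overline\bL,\Delta\times\bL)$. Lemma \ref{triangle}
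applies, since the first and last tangent spaces coincide. It shows that
$\bar e\cdot e$ is congruent to the Poincar\'e dual of the graph of
$L\to\Delta$. Integration along $\Delta$ is a chain map by Condition \ref{floer}
(2), and it takes this class to the unit. So $\bL$ is gauge equivalent to
$\overline\bL$. Conversely, multiplication by gauge equivalences transports both
$e$ and $\bar e$ to every object in this class.

The required chain maps are $y\mapsto e\cdot\mathfrak k(y)$ and
$y\mapsto\mathfrak k(y)\cdot\bar e$, with the bounding cochains inserted. They are
$\equiv\mathrm{id}$ by \eqref{unit}, and hence invertible.
\end{proof}

\begin{defn}
A \emph{cut} of a regular 3-manifold $M$ is an odd surface $S$ in its interior
such that:
\begin{enumerate}
\item each component of $S$ is separating;
\item the complement $N$ of an open collar of $S$ is regular, and $K_S=R(N)$ is
embedded in $R(\partial N)=Z\times R(\partial M)$.
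\end{enumerate}
\end{defn}

By (1), the signs $\pm1$ in gluing flat connections along $S$ can be absorbed on
the pieces. So $R(M)=K_S\times_Z\Delta$. This fiber product is transversal, by
the Mayer--Vietoris sequence and $H^2(M)=0$. Apply Corollary \ref{monotone} to
the doubles of the components of $N$. It shows that every nonconstant holomorphic
disk on $K_S$ has Maslov index at least $4$. Hence $\m_0$ lies in negative degree
and vanishes. So Proposition \ref{compose} gives a gauge equivalence class $b_S$
of bounding cochains on $R(M)$.

\begin{lem}\label{zero}
If $R(M)$ is embedded, then $b_S=0$. Here $M$ may be disconnected.
\end{lem}

\begin{proof}
Put $L=R(M)$. As above, $0$ is a bounding cochain of $L$. Each component of
$\Delta\times L$ contains exactly one component of $K_S\cap(\Delta\times L)$. So a
strip for this pair begins and ends on the same component, and closes up to a
loop of paths. The pair comes from dividing the double of $M$ into $N$ and
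$(S\times[0,1])\sqcup M$. By Corollary \ref{monotone}, applied to each component
of the double, a nonconstant strip has Maslov index at least $4$. So it lowers
degree, and $\m_1(\one)=0$.
\end{proof}

\begin{lem}\label{refine}
If $S$ and $S\sqcup S'$ are cuts of $M$, then $b_S=b_{S\sqcup S'}$.
\end{lem}

\begin{proof}
The surface $S'$ is a cut of $N$; let $\Delta'$ be its diagonal. By Lemma
\ref{zero}, $(K_S,0)$ is adapted to $K_{S\sqcup S'}$. Let $\bL$ be adapted to
$K_S$. Proposition \ref{compose} and Condition \ref{floer} (2) give
\[
CF(K_S,\Delta\times\bL)\cong CF(K_{S\sqcup S'},\Delta'\times(\Delta\times\bL))
\cong CF(K_{S\sqcup S'},(\Delta'\times\Delta)\times\bL).
\]
Both maps are $\equiv\mathrm{id}$. So $\bL$ is adapted to $K_{S\sqcup S'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (1) and (3)]
Since $\langle w_2,[\Sigma]\rangle=0$, the number of components of $\Sigma$ is
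even. Divide them into two sets of odd size. Choose a Heegaard splitting
$M=W_1\cup_SW_2$ into compression bodies which induces this partition. The
connected surface $S$ is homologous to $\partial_-W_1$, so it is odd.

Up to homotopy, $W_i$ is $\partial_-W_i$ with 1-cells attached. So
$H^2(W_i)=H^2(\partial_-W_i)=0$, and $W_i$ is regular. Since
$\pi_1(S)\to\pi_1(W_i)$ is onto, $R(W_i)\to R(S)$ is injective. Thus $S$ is a
cut, and we define $b_M=b_S$. Statement (3) is Lemma \ref{zero}.

We show that $b_S$ does not depend on $S$. An isotopy of $S$ changes the data
$(Z,\Delta,K_S)$ only by an isomorphism. Consider two further moves.
\begin{enumerate}
\item[(i)] Stabilize $S$, by adding to $W_1$ a trivial 1-handle inside $W_2$.
\item[(ii)] Add to $W_1$ the collars of two components of $\partial_-W_2$,
together with tubes around vertical arcs joining them to $S$.
\end{enumerate}
Each move gives a Heegaard surface $S'$. For (ii) this holds because a thickened
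surface with a vertical tube removed is a handlebody. In both cases $S'$ can be
pushed into the interior of $W_2$, and it then divides $W_2$ into two compression
bodies. So $S\sqcup S'$ is a cut, and Lemma \ref{refine} gives
$b_S=b_{S\sqcup S'}=b_{S'}$.

Any two partitions into sets of odd size are related by moving two elements at a
time. Any two Heegaard splittings with the same partition have a common
stabilization, by the Reidemeister--Singer theorem \cite{Sc}. This proves (1).
\end{proof}

\section{Gluing isomorphism: the immersed case}\label{glueimm}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Choose Heegaard surfaces $S_i\subset M_i$ as above, with complements $N_i$ and
diagonals $\Delta_i\subset Z_i$. Write
\[
K_1=R(N_1)\subset Z_1\times X,\qquad K_2=R(N_2)\subset X\times Z_2,\qquad
\bL_i=(R(M_i),b_{M_i}).
\]
Multiplication by $\Delta_1$ takes a cycle $\equiv\one$ to a cycle $\equiv\one$.
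So, by Condition \ref{floer} (2), the object $\Delta_1\times\bL_2$ is adapted to
$\Delta_1\times K_2$, with respect to the diagonal $\Delta_2$. We apply the first
isomorphism of Proposition \ref{compose} to $\bL_1$, and then the second to
$\Delta_1\times\bL_2$:
\begin{equation}\label{two}
CF(\bL_1,\bL_2)\cong CF(K_1,\Delta_1\times\bL_2)
\cong CF(K_1\times\Delta_2,\Delta_1\times K_2).
\end{equation}
The last pair is embedded and transversal, and its bounding cochains are zero.
It is the pair $(R(Y_0),R(Y_1))$ for the division of $Y$ into
\[
Y_0=N_1\sqcup(S_2\times[0,1]),\qquad Y_1=(S_1\times[0,1])\sqcup N_2 .
\]
Since $S_i$ is connected and separates $M_i$, a gauge transformation lifts over
$Y_0$ and $Y_1$ if and only if it lifts over $M_1$ and $M_2$. So the two
divisions of $Y$ define the same instanton complex. Theorem \ref{embedded}
identifies it with the right side of \eqref{two}. All three isomorphisms are
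$\equiv\mathrm{id}$.
\end{proof}

\section{Concluding remarks}

\subsection{The role of embeddedness}
Lemma \ref{key} fails for immersions, since two chords with the same image can
start on different sheets and have different actions. For example, if $\Sigma$
consists of tori then $X$ is a point, and the multiplier detects nothing. The
whole instanton differential must then be carried by the bounding cochains.
Cutting along a Heegaard surface supplies enough holonomy functions to tell the
sheets apart.

\subsection{The role of the small parameter}
The number $\ve$ is used only to bound the multiplier, and is then fixed. We take
no limit $\ve\to0$, and we claim no bijection between instantons and strips. The
two theories are compared only at their critical points, through Lemma
\ref{chords}.

\end{document}
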